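\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\providecommand{\set}[1]{\{#1\}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Estimates for the curvature tensor]
{On $L^p$ and weak type-$(1,1)$ estimates for the curvature tensor under a lower Ricci bound}
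\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a complete $n$-manifold with nonnegative Ricci curvature, the $L^p$ mean of the full curvature tensor over a ball $B$ of radius $R$ is at most $C(n,p)R^{n-2}/\abs{B}$ for every $p<1$. No noncollapsing is assumed, and the estimate also holds locally under a negative lower Ricci bound. Both the range of $p$ and the dependence on the volume are sharp. Thus the integral curvature bound asked for by Yau, which was recently found to fail for $p=1$, holds for every smaller exponent and for the whole curvature tensor. The main ingredients are a weak type-$(1,1)$ estimate for the curvature that needs only $n-1$ harmonic coordinates, and a codimension two bound for the points of an $\RCD$ space at which a tangent cone fails to split.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a complete connected Riemannian manifold without boundary, of dimension $n\ge3$. We denote its Riemann, Ricci, and scalar curvatures by $\Rm$, $\Ric$, and $\Scal$. We write $B(x,r)$ for the open ball with center $x$ and radius $r$, $\abs{E}$ for the volume of a set $E$, and $\fint_E$ for the mean over $E$. We are interested in a priori bounds for the curvature on $B(x,R)$ that follow from the single assumption
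\begin{equation}\label{ricci}
\Ric\ge-(n-1)R^{-2}\quad\text{on }M.
\end{equation}

In \cite[Problem~9]{Ya92}, Yau asked whether $R^{2-n}\int_{B(x,R)}\Scal$ stays bounded as $R\to\infty$ when $\Ric\ge0$. The local form of the question, stated by Naber \cite[\S3]{Na20}, is whether \eqref{ricci} implies
\begin{equation}\label{yau}
\fint_{B(x,R)}\Scal\le C(n)\,\frac{R^{n-2}}{\abs{B(x,R)}}.
\end{equation}
Petrunin \cite{Pe09} proved this under a lower bound on the sectional curvature. Under \eqref{ricci} alone, it was recently disproved by Hao and Zhu \cite{HZ26}, Xu \cite{Xu26}, and Cheng \cite{Ch26}; see Qin \cite{Qi26} for a positive result on noncollapsed three-manifolds. On the other hand, the best known consequence of \eqref{yau} is true. This is Gromov's conjecture \cite{Gr86} that $\Ric\ge0$ and $\Scal\ge1$ force $\abs{B(x,R)}\le C(n)R^{n-2}$, which was proved by Antonelli \cite{An26}, Ge \cite{Ge26}, and Kong and Zhu \cite{KZ26}.

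This leaves the problem of finding which integral curvature bounds do follow from \eqref{ricci}. For the Ricci tensor, Jiang and Naber obtained an $L^p$ bound for all $p<1$ under the noncollapsing assumption $\abs{B(x,R)}\ge vR^n$; see \cite{JN21} and \cite[Theorem~2.17]{Na20}. Without this assumption, Smith \cite{Sm} obtained such a bound for $p<\frac12$. For the full curvature tensor, the estimates of \cite{CN15,JN21} require noncollapsing and a two-sided Ricci bound. Our first theorem determines all the admissible exponents.

\begin{theorem}\label{thm-main}
Let $M$ satisfy \eqref{ricci} and let $0<p<1$. Then for any $x\in M$, we have
\begin{equation}\label{main}
\left(\fint_{B(x,R)}\abs{\Rm}^p\right)^{\frac1p}\le C\,\frac{R^{n-2}}{\abs{B(x,R)}},
\end{equation}
where $C=C(n,p)$. In particular, $\Ric\ge-(n-1)$ implies $\int_{B(x,1)}\abs{\Rm}^p\le C(n,p)$.
\end{theorem}

Theorem~\ref{thm-main} is proved in Section~\ref{sec2}. By the examples in \cite{HZ26,Xu26,Ch26}, the estimate \eqref{main} fails for $p=1$ in every dimension $n\ge3$. The dependence on the volume cannot be improved either. Indeed, on the product of $\bR^{n-2}$ with a round two-sphere of radius $a\le R$, both sides of \eqref{main} are comparable to $a^{-2}$.

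Chebyshev's inequality turns \eqref{main} into the following extension of the volume growth theorem mentioned above, in which no positivity of the scalar curvature is required.

\begin{corollary}
Let $M$ satisfy \eqref{ricci}, and let $0<p<1$ and $\theta>0$. If $\abs{\Rm}\ge1$ on a subset of $B(x,R)$ of volume at least $\theta\abs{B(x,R)}$, then $\abs{B(x,R)}\le C(n,p)\,\theta^{-1/p}R^{n-2}$.
\end{corollary}

The curvature tensor enters the proof of Theorem~\ref{thm-main} through the next estimate. It is essential that only $n-1$ functions appear in it, since this makes it useful on balls that are collapsed in one direction.

\begin{theorem}\label{thm-weak}
Assume $\Ric\ge-(n-1)$. Let $u^1,\ldots,u^{n-1}$ be harmonic in $B(o,4)$ with $\abs{\nabla u^a}\le2$, and set $J=\abs{du^1\wedge\cdots\wedge du^{n-1}}$. Then for any $t>0$,
\[
\bigl|\set{x\in B(o,1): J^6\abs{\Rm}>t}\bigr|\le\frac{C}{t}\,\abs{B(o,1)},
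\]
where $C=C(n)$.
\end{theorem}

To apply Theorem~\ref{thm-weak}, we must show that the set where such coordinates are unavailable is small. We do this in limit spaces.

\begin{definition}
A point $y$ of a geodesic metric space is \emph{straight} if $r^{-1}\diam B(y,r)\to2$ as $r\to0$.
\end{definition}

The straight points form a Borel set. In an $\RCD(0,N)$ space, $y$ is straight exactly when every tangent cone at $y$ contains a line through its base point.

\begin{theorem}\label{thm-straight}
Let $N\ge2$ be an integer, let $\frac12\le p<1$, and let $(Y,d,\fm)$ be an $\RCD(0,N)$ space with more than one point. Let $\nu$ be a finite Borel measure on $Y$ such that, for some constant $C$,
\begin{equation}\label{growth}
\nu(B(y,t))\le C\,\fm(B(y,t))^{1-p}\,t^{(N-2)p},\quad\forall y\in Y,\quad\forall t\in(0,1].
\end{equation}
Then $\nu$-almost every point is straight.
\end{theorem}

By Frostman's lemma and the Bishop--Gromov inequality, it follows that the points which are not straight form a set of Hausdorff dimension at most $N-2$. The bound $N-1$ goes back to Cheeger and Colding \cite{CC97}; see \cite[\S3.2]{DG18}. The examples of Pan and Wei \cite{PW22} show that in a collapsed space this set may have larger dimension than the regular set.

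Section~\ref{sec2} contains the background on limit spaces, the proof of Theorem~\ref{thm-straight}, and the deduction of Theorem~\ref{thm-main} from the other two theorems. Theorem~\ref{thm-weak} is proved in Section~\ref{sec3}, which is independent of Section~\ref{sec2}. It relies on a Calder\'on--Zygmund lemma whose proof is placed in the Appendix.

We close this section with some remarks on methods and scope. In the Appendix, the cancellation condition in the Calder\'on--Zygmund decomposition is adapted to the equation. Escauriaza \cite{Es94} and Dong, Escauriaza, and Kim \cite[\S3]{DEK18} used this technique for non-divergence form operators, and the latter paper also uses weak type-$(1,1)$ bounds to control $L^p$ means with $p<1$ across scales. The completion of $n-1$ one-forms to a coframe by the Hodge star is known from the work on Gromov's conjecture; see \cite{An26}. To reach the full curvature tensor, we combine it with a weak type estimate for the system $d+d^*$. Our constant in \eqref{main} comes from a compactness argument and is not explicit. We make no claim about the case $p=1$ on noncollapsed balls \cite[Conjecture~2.18]{Na20}.

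\section{Proof of Theorems \ref{thm-main} and \ref{thm-straight}}\label{sec2}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ whose dependence is specified in each proof. Convergence of pointed spaces is understood in the pointed measured Gromov--Hausdorff sense, with the measures normalized to give mass one to the unit ball about the base point.

\subsection{Preliminary lemmas}

Recall that $\RCD(K,N)$ spaces are proper and geodesic, and that they form a compact class containing the complete $N$-manifolds with $\Ric\ge K$; see \cite{GMS15}. They satisfy the Bishop--Gromov and Poincar\'e inequalities, and hence the weak Harnack inequality for nonnegative superharmonic functions; see \cite{BB11}. We also need the following facts about an $\RCD(0,N)$ space $(Y,d,\fm)$ with $N\ge2$ that is not a point. The constants in them depend only on $N$.

\begin{enumerate}[(F1)]
\item
If $Y$ contains a line, then it is isomorphic to $\bR\times Y'$, where $Y'$ is an $\RCD(0,N-1)$ space, possibly a point \cite{Gi13}.
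\item
At $\fm$-almost every point the tangent cone is unique and equal to $\bR^k$, where $1\le k\le N$ does not depend on the point \cite{MN19,BS20}. In particular, $\fm$-almost every point is straight.
\item
If $\Delta h=f$ in $B(y,2r)$, then by \cite{Ji14},
\[
\norm{\nabla h}_{L^\infty(B(y,r))}\lesssim r^{-1}\fint_{B(y,2r)}\abs{h}\,d\fm+r\norm{f}_{L^\infty(B(y,2r))}.
\]
\item
The heat kernel $H$ is continuous, and by \cite{JLZ16},
\[
H(x,y,\tau)+\sqrt\tau\,\abs{\nabla_yH(x,y,\tau)}\lesssim\fm(B(y,\sqrt\tau))^{-1}e^{-d(x,y)^2/6\tau}.
\]
\item
If $h$ is harmonic in an open set and $\beta>\frac{N-2}{N-1}$, then $\abs{\nabla h}^\beta$ belongs to $W^{1,2}_{\rm loc}$ and is subharmonic there \cite[Theorem~3.4]{GV23}.
\end{enumerate}

For a map $u=(u^1,\ldots,u^j)$, let $\mathbf G_u$ denote the matrix with entries $\langle\nabla u^a,\nabla u^b\rangle$. The next lemma combines the stability of harmonic functions \cite[Theorem~4.4]{AH18} with the functional form of (F1) in \cite[Lemma~1.21]{ABS19}.

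\begin{lemma}\label{lem-limit}
Let $(X_i,x_i)$ be $\RCD(-\delta_i,N)$ spaces converging to $(X,x)$, where $\delta_i\to0$, and let $j\le N-1$. Let $u_i:B(x_i,R_i)\to\bR^j$ be harmonic, with $R_i\to\infty$, $u_i(x_i)=0$, $\abs{\nabla u_i^a}\le2$, and
\[
\fint_{B(x_i,R)}\abs{\mathbf G_{u_i}-\mathbf I}\to0,\quad\forall R>0.
\]
Then a subsequence of $u_i$ converges locally uniformly to a harmonic map $u:X\to\bR^j$ with $\mathbf G_u=\mathbf I$. Moreover, $X$ is isomorphic to $\bR^j\times Y$, where $Y$ is an $\RCD(0,N-j)$ space, possibly a point.
\end{lemma}

If $Y$ is a point, then $u$ is affine by Liouville's theorem, and so it is an isometry of $\bR^j$.

\begin{definition}
A harmonic map $u:B(x,r)\to\bR^j$ on a manifold is a \emph{$(j,\delta)$-splitting} if $\abs{\nabla u^a}\le2$ and
\[
\fint_{B(x,r)}\left(\abs{\mathbf G_u-\mathbf I}+r^2\abs{\nabla^2u}^2\right)\le\delta.
\]
We call $y$ a \emph{$(j,\delta)$-point} if $B(y,t)$ carries a $(j,\delta)$-splitting for each $0<t\le1/\delta$. Every point is a $(0,\delta)$-point. A pointed space is \emph{$(j,\delta)$-close} if its pointed Gromov--Hausdorff distance to some product $\bR^j\times Z$ is less than $\delta$.
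\end{definition}

A $(j,\delta)$-point remains one when the metric is multiplied by a constant greater than one. The following result is due to Cheeger and Colding \cite{CC96}; see \cite[\S1.1]{CN15} for this formulation.

\begin{lemma}\label{lem-cc}
For any $R,\varepsilon>0$, there is $\delta=\delta(n,R,\varepsilon)>0$ such that if $\Ric\ge-\delta$ and $(M,x)$ is $(j,\delta)$-close, then $B(x,R)$ carries a $(j,\varepsilon)$-splitting.
\end{lemma}

By H\"older's inequality, it is enough to prove Theorem~\ref{thm-main} for $p\ge\frac12$. From now on we fix
\[
\tfrac12\le p<1,\qquad q=\tfrac12(1+p).
\]
We say that a countable family of balls $B(y_k,r_k)$ is \emph{$\varepsilon$-thin in $B(x,r)$} if $y_k\in B(x,r)$, $r_k\le r$, and
\[
\sum_k(r/r_k)^{2q}\,\abs{B(y_k,r_k)}\le\varepsilon\abs{B(x,r)}.
\]
The next lemma is a standard maximal function argument of the Cheeger--Colding theory.

\begin{lemma}\label{lem-prop}
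For any $\varepsilon\in(0,1)$, there is $\varepsilon'=\varepsilon'(n,p,\varepsilon)>0$ with the following property. Let $\Ric\ge-1$ and let $u$ be a $(j,\varepsilon')$-splitting on $B(x,2/\varepsilon)$. Then there is an $\varepsilon$-thin family in $B(x,1)$ such that, for every $y\in B(x,1)$ outside its union, $u$ is a $(j,\varepsilon)$-splitting on $B(y,t)$ for all $0<t\le1/\varepsilon$.
\end{lemma}

\begin{proof}
Here the constants depend on $n$, $p$, and $\varepsilon$. Let $\tau=\sqrt{\varepsilon'}$. Call $y\in B(x,1)$ bad if $t^{2q}\fint_{B(y,t)}\abs{\nabla^2u}^2>\tau$ for some $t\le\frac15$. By Vitali's lemma, there are disjoint balls $B(y_k,t_k)$ of this kind such that the balls $B(y_k,5t_k)$ cover the bad points. We have
\[
\sum_k(5t_k)^{-2q}\abs{B(y_k,5t_k)}\lesssim\tau^{-1}\int_{B(x,2)}\abs{\nabla^2u}^2\lesssim\tau\abs{B(x,1)}.
\]
Suppose that $y\in B(x,1)$ is not bad. For $\frac1{10}\le t\le1/\varepsilon$, volume doubling shows that $u$ is a $(j,C\varepsilon')$-splitting on $B(y,t)$. For $t\le\frac15$, we have $t^2\fint_{B(y,t)}\abs{\nabla^2u}^2\le\tau$, and the Poincar\'e inequality gives
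\[
\fint_{B(y,t)}\Bigl|\mathbf G_u-\fint_{B(y,t)}\mathbf G_u\Bigr|\lesssim t\fint_{B(y,t)}\abs{\nabla^2u}\le\sqrt\tau\,t^{1-q}.
\]
Summing over dyadic radii, we get $\fint_{B(y,t)}\abs{\mathbf G_u-\mathbf I}\lesssim\sqrt\tau$. It remains to take $\varepsilon'$ small.
\end{proof}

Our last preliminary lemma is a variant of a result of De Philippis and N\'u\~nez-Zimbr\'on \cite{DN23}.

\begin{lemma}\label{lem-vanish}
Let $Y$ be an $\RCD(0,N)$ space, $N\ge2$, and suppose that $z\in Y$ is not straight. If $h$ is harmonic near $z$, then $\norm{\nabla h}_{L^\infty(B(z,r))}\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Suppose that $L(r):=\norm{\nabla h}_{L^\infty(B(z,r))}$ decreases to $L>0$. By (F5), the function $L(4r)-\abs{\nabla h}$ is nonnegative and superharmonic in $B(z,4r)$. Its essential infimum over $B(z,r)$ is $L(4r)-L(r)$, which tends to zero. Since this function is bounded, the weak Harnack inequality yields
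\[
\fint_{B(z,r)}\bigl|\abs{\nabla h}^2-L^2\bigr|\,d\fm\to0\quad\text{as }r\to0.
\]
Thus, for any $r_i\to0$, Lemma~\ref{lem-limit} applies to the functions $(h-h(z))/(Lr_i)$ on $(Y,d/r_i,z)$. Every tangent cone at $z$ then splits off $\bR$, and so $z$ is straight, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-straight}}

We first dispose of the case $N=2$. If $k=1$ in (F2), then $Y$ is a line, a half-line, a circle, or a segment \cite{KL16}. If $k=2$, then $\fm$ is a multiple of the two-dimensional Hausdorff measure \cite{BGHZ23}, and $Y$ is an Alexandrov surface \cite{LS23}. On such a surface, the tangent cone is a plane or a half-plane except at countably many points. In both cases, all but countably many points are straight. Since $\fm$ has no atoms, neither does $\nu$ by \eqref{growth}, and we are done.

Let $N\ge3$ and suppose that the conclusion fails. Then there is a compact set $E$ with $\nu(E)>0$ that contains no straight point. By (F2), we have $\fm(E)=0$. After shrinking $E$ and dilating the metric, we may assume that $E\subset B(o,1)$ for some $o\in Y$ and that $\diam Y>20$. We may also assume that $\nu(E\cap B(x,r))>0$ for all $x\in E$ and $r>0$. In this subsection, constants may depend on $Y$, $o$, $N$, $p$, and the constant in \eqref{growth}.

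For $x\in E$, define a Green's function in $B(o,8)$ by
\[
G_x=\int_0^1H(x,\cdot,\tau)\,d\tau+h_x,
\]
where $h_x\in W^{1,2}_0(B(o,8))$ solves $-\Delta h_x=H(x,\cdot,1)$. For any Lipschitz function $\varphi$ with compact support in $B(o,8)$, we have
\begin{equation}\label{flux}
\int\langle\nabla G_x,\nabla\varphi\rangle\,d\fm=\varphi(x).
\end{equation}
In particular, $G_x$ is harmonic in $B(o,8)\setminus\set{x}$. If $x\to x_0$ in $E$, then $G_x\to G_{x_0}$ in $L^2_{\rm loc}(B(o,8)\setminus\set{x_0})$ by (F4). Hence, by (F3),
\begin{equation}\label{cont}
\abs{\nabla G_x}\to\abs{\nabla G_{x_0}}\quad\text{in }L^\infty_{\rm loc}(B(o,8)\setminus\set{x_0}).
\end{equation}
We set
\[
\beta=\frac{N-1-p}{N-1},\qquad W_x=\abs{\nabla G_x}^\beta.
\]
Note that $1-p\le\frac12\le\frac{N-2}{N-1}<\beta<1$. By (F5), $W_x$ is subharmonic away from $x$.

\begin{lemma}\label{lem-tail}
For each $\tau>0$, the quantity $W_x(y)$ is essentially bounded, uniformly for $x\in E$ and $y\in B(o,4)$ with $d(x,y)\ge\tau$. Moreover,
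\[
\lim_{\tau\to0}\ \operatorname*{ess\,sup}_{y\in B(o,4)\setminus E}\ \int_{E\cap B(y,\tau)}W_x(y)\,d\nu(x)=0.
\]
\end{lemma}

\begin{proof}
Let $y\in B(o,4)$ and $m_l=\fm(B(y,2^{-l}))$, so that $2^{-lN}\lesssim m_l\lesssim1$ for $l\ge0$. By (F3), we have $\abs{\nabla h_x}\lesssim1$ in $B(o,4)$. If $d(x,y)\ge2^{-k-1}$ with $k\ge0$, then (F4) and volume doubling give
\[
\abs{\nabla G_x}(y)\lesssim1+\sum_{l=0}^\infty\frac{2^{-l}}{m_l}\exp(-c4^{l-k})\lesssim\sum_{l=0}^k\frac{2^{-l}}{m_l}.
\]
This proves the first assertion. Since $\beta<1$, it also shows that $W_x(y)\lesssim\sum_{l\le k}(2^{-l}/m_l)^\beta$. For $l\le k$, we use \eqref{growth}, $m_k\le m_l$, and $1-p-\beta<0$ to obtain
\[
\nu(B(y,2^{-k}))\left(\frac{2^{-l}}{m_l}\right)^\beta\lesssim m_l^{1-p-\beta}\,2^{-l\beta-k(N-2)p}\lesssim2^{-l(N-2p-(N-1)\beta)}\,2^{-(k-l)(N-2)p}.
\]
Here $N-2p-(N-1)\beta=1-p$ and $(N-2)p\ge1-p$. Summing over dyadic annuli about $y$, we find
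\[
\int_{E\cap B(y,2^{-k_0})}W_x(y)\,d\nu(x)\lesssim\sum_{k\ge k_0}(k+1)\,2^{-k(1-p)},
\]
and the second assertion follows.
\end{proof}

Let $C_0>0$ be an upper bound for all $W_x$, $x\in E$, on $B(o,4)\setminus B(o,2)$. The key point is that the same bound holds up to the pole.

\begin{lemma}\label{lem-pole}
For every $x_0\in E$, we have $W_{x_0}\le C_0$ almost everywhere in $B(o,4)$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$, let $F=E\cap\overline B(x_0,\varepsilon)$ and
\[
W=\fint_FW_x\,d\nu(x)\quad\text{in }B(o,4)\setminus F.
\]
By \eqref{cont}, $W$ is a limit in $L^\infty_{\rm loc}(B(o,4)\setminus F)$ of finite convex combinations of the nonnegative subharmonic functions $W_x$. By Caccioppoli's inequality, $W$ belongs to $W^{1,2}_{\rm loc}$ and is subharmonic in $B(o,4)\setminus F$.

We claim that $W\le C_0$ almost everywhere near each $z\in F$. By Lemma~\ref{lem-tail}, we can fix $\tau>0$ so small that the poles $x\in F\cap B(z,\tau)$ contribute at most $C_0/2$ to $W$ on $B(z,\tau)$. For $\rho\le\tau/2$, the contribution of the other poles on $B(z,\rho)$ is at most
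\[
\frac1{\nu(F)}\int_{F\setminus B(z,\tau)}\norm{W_x}_{L^\infty(B(z,\rho))}\,d\nu(x).
\]
The integrand is uniformly bounded by Lemma~\ref{lem-tail}. Since $z$ is not straight, it tends to zero as $\rho\to0$ for each $x$, by Lemma~\ref{lem-vanish}. The claim follows by dominated convergence.

Therefore, $(W-C_0)_+$ vanishes near $F$ and outside $B(o,2)$, and is an admissible test function for the inequality $\Delta W\ge0$. Its extension by zero to $Y$ then has zero gradient, so it vanishes. Thus $W\le C_0$ in $B(o,4)\setminus F$. We conclude by letting $\varepsilon\to0$ and using \eqref{cont}.
\end{proof}

Now let $x\in E$ and $t\le1$, and take $\varphi=(1-d(\cdot,x)/t)_+$ in \eqref{flux}. By Lemma~\ref{lem-pole}, we get $t\lesssim\fm(B(x,t))$. Since $N\ge3$, the condition \eqref{growth} yields
\[
\nu(B(x,t))\lesssim\fm(B(x,t))^{1-p}\,t^p\lesssim\fm(B(x,t)).
\]
Summing over a maximal $t$-separated subset of $E$, we obtain $\nu(E)\lesssim\fm(\set{d(\cdot,E)<t})$. The right-hand side tends to $\fm(E)=0$ as $t\to0$. This contradiction proves Theorem~\ref{thm-straight}.
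\qed

\subsection{Proof of Theorem~\ref{thm-main}}

In this subsection, the constants implicit in $\lesssim$ depend only on $n$ and $p$. On a space with measure $\fm$, which on a manifold is the Riemannian volume, we set
\[
w(y,t)=\fm(B(y,t))^{1-p}\,t^{(n-2)p}.
\]
Then \eqref{main} reads $\int_{B(x,R)}\abs{\Rm}^p\lesssim w(x,R)$, and the two sides scale in the same way. Suppose that the Ricci curvature is at least $-(n-1)$, $d(x,y)\le r$, and $t\le r\le1$. The Bishop--Gromov inequality gives $\fm(B(y,t))\gtrsim(t/r)^n\,\fm(B(x,r))$, and thus
\begin{equation}\label{gauge}
\frac{w(y,t)}{w(x,r)}\lesssim\left(\frac rt\right)^{2p}\frac{\fm(B(y,t))}{\fm(B(x,r))}.
\end{equation}

We prove the following two statements by downward induction on $j$.

\begin{enumerate}
\item[$(\mathrm A_j)$]
There are $\delta,C>0$, depending only on $n$ and $p$, such that if $\Ric\ge-\delta$ and $S\subset B(x,1)$ is a Borel set of $(j,\delta)$-points, then $\int_S\abs{\Rm}^p\le Cw(x,1)$.
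\item[$(\mathrm B_j)$]
For each $\varepsilon>0$ there are $\delta,C>0$, depending only on $n$, $p$, and $\varepsilon$, such that the following holds. If $\Ric\ge-\delta$ and $(M,x)$ is $(j,\delta)$-close, then there is an $\varepsilon$-thin family $\set{B_k}$ in $B(x,1)$ with
\[
\int_{B(x,1)\setminus\bigcup_kB_k}\abs{\Rm}^p\le Cw(x,1).
\]
\end{enumerate}

\begin{lemma}\label{lem-start}
The statement $(\mathrm B_{n-1})$ holds. For $1\le j\le n-2$, $(\mathrm A_j)$ implies $(\mathrm B_j)$.
\end{lemma}

\begin{proof}
It suffices to consider small $\varepsilon$. If $\delta$ is small enough, Lemmas~\ref{lem-cc} and \ref{lem-prop} provide a harmonic map $u:B(x,2/\varepsilon)\to\bR^j$ and an $\varepsilon$-thin family $\set{B_k}$ in $B(x,1)$. Let $S=B(x,1)\setminus\bigcup_kB_k$. For $y\in S$ and $t\le1/\varepsilon$, the map $u$ is a $(j,\varepsilon)$-splitting on $B(y,t)$. In particular, $S$ consists of $(j,\varepsilon)$-points, which proves the second assertion.

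Let $j=n-1$. Letting $t\to0$, we see that $\abs{\mathbf G_u-\mathbf I}\le\varepsilon$ on $S$, and so $J=(\det\mathbf G_u)^{1/2}\ge\frac12$ there. By Theorem~\ref{thm-weak} and the bound $\abs{B(x,1)}\lesssim1$,
\[
\int_S\abs{\Rm}^p\lesssim\abs{B(x,1)}\int_0^\infty t^{p-1}\min(1,t^{-1})\,dt\lesssim\abs{B(x,1)}\lesssim w(x,1).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop-step}
For $0\le j\le n-2$, $(\mathrm B_{j+1})$ implies $(\mathrm A_j)$.
\end{proposition}

Lemma~\ref{lem-start} and Proposition~\ref{prop-step} give $(\mathrm A_0)$. Under \eqref{ricci}, a rescaled form of $(\mathrm A_0)$ applies to all balls of radius $cR$, where $c=c(n,p)\in(0,1)$. Covering $B(x,R)$ by boundedly many of them, we obtain \eqref{main}. It thus remains to prove the proposition.

Assume that $(\mathrm B_{j+1})$ holds and $(\mathrm A_j)$ fails. We say that $(M_i,x_i,S_i)$ is a \emph{concentrating sequence} if there are $\delta_i\to0$ and $C_1<\infty$ such that:

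\begin{enumerate}[i)]
\item
$\Ric\ge-\delta_i$ on $M_i$, and $S_i\subset B(x_i,1)$ is a Borel set of $(j,\delta_i)$-points containing $x_i$;
\item
$\Lambda_i:=w(x_i,1)^{-1}\int_{S_i}\abs{\Rm}^p\to\infty$;
\item
the probability measure $\mu_i$ with density proportional to $\chi_{S_i}\abs{\Rm}^p$ satisfies
\begin{equation}\label{frost}
\mu_i(B(y,t))\le C_1\frac{w(y,t)}{w(x_i,1)},\quad\forall y\in M_i,\quad\forall t\in(0,1].
\end{equation}
\end{enumerate}

We pass to subsequences freely, and so we always assume that $(M_i,x_i)$ converges to a space $(X,d,\fm)$. Take $(j,\delta_i)$-splittings on $B(x_i,R_i)$, where $R_i\to\infty$ and $\delta_iR_i^n\to0$. Lemma~\ref{lem-limit} then shows that
\begin{equation}\label{split}
X=\bR^j\times Y,\quad\text{where $(Y,d_Y,\fm_Y)$ is an $\RCD(0,N)$ space and $N=n-j\ge2$.}
\end{equation}

\begin{lemma}\label{lem-exist}
There exists a concentrating sequence.
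\end{lemma}

\begin{proof}
Since $(\mathrm A_j)$ fails, there are manifolds with $\Ric\ge-\delta_i$, $\delta_i\to0$, and Borel sets $S_i\subset B(x_i,1)$ of $(j,\delta_i)$-points that satisfy ii). Let $\sigma_i$ be the measure with density $\chi_{S_i}\abs{\Rm}^p$, and set
\[
\Theta_i=\sup\left\{\frac{\sigma_i(B(y,t))}{w(y,t)}:y\in S_i,\ 0<t\le1\right\}.
\]
The quotient is $\lesssim t^{2p}\sup_{S_i}\abs{\Rm}^p$, so $\Theta_i$ is finite. For any $y\in M_i$ and $t\le1$, the set $S_i\cap B(y,t)$ is covered by boundedly many balls of radius $t$ centered in it. Hence $\sigma_i(B(y,t))\lesssim\Theta_iw(y,t)$, and in particular $\Theta_i\to\infty$. Choose $y_i\in S_i$ and $t_i\le1$ at which the quotient is at least $\Theta_i/2$. The manifolds $(M_i,t_i^{-2}g_i)$, with base points $y_i$ and sets $S_i\cap B(y_i,t_i)$, form a concentrating sequence.
\end{proof}

The next lemma is responsible for the sharp power of the volume in \eqref{main}. We zoom in to the scale at which the collapsed directions become visible, in the spirit of the rescaling theorem of Kapovitch and Wilking \cite{KW11}.

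\begin{lemma}\label{lem-fiber}
If $j=n-2$, there exists a concentrating sequence for which $Y$ is not a point.
\end{lemma}

\begin{proof}
Take a concentrating sequence and suppose that $X=\bR^{n-2}$. Let $\varepsilon_i\to0$ so slowly that $B(x_i,2/\varepsilon_i)$ carries a splitting $u_i$ to which Lemma~\ref{lem-prop} applies with $\varepsilon=\varepsilon_i$. Let $S_i'$ be the part of $S_i$ outside the resulting $\varepsilon_i$-thin family. By \eqref{frost} and \eqref{gauge}, we have $\mu_i(S_i')\ge\frac12$ for large $i$. For any choice of $y_i\in S_i'$ and $t_i\in(0,1]$, Lemma~\ref{lem-limit} applies to the maps
\begin{equation}\label{rescaled}
t_i^{-1}(u_i-u_i(y_i))\quad\text{on }(M_i,t_i^{-2}g_i,y_i).
\end{equation}

For $y\in S_i'$, define
\[
r_i(y)=\max\bigl\{d(y,z):d(y,z)\le2,\ \abs{u_i(z)-u_i(y)}\le\tfrac12d(y,z)\bigr\}.
\]
This number is positive because the differential of $u_i$ at $y$ has a nontrivial kernel. When $t_i=1$, every limit of the maps \eqref{rescaled} is an isometry of $\bR^{n-2}$. Therefore $\sup_{S_i'}r_i\to0$.

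Fix a large $i$. By Vitali's lemma, there are disjoint balls $B(y_k,r_k)$, with $y_k\in S_i'$ and $r_k=r_i(y_k)\le\frac15$, such that the balls $B(y_k,5r_k)$ cover $S_i'$. For $k\ne l$, we have $r_k+r_l\le d(y_k,y_l)\le2$. By the definition of $r_k$,
\[
\abs{u_i(y_k)-u_i(y_l)}>\tfrac12(r_k+r_l).
\]
So the Euclidean balls with centers $u_i(y_k)$ and radii $r_k/2$ are disjoint. They lie in a ball of radius $C(n)$ in $\bR^{n-2}$, and thus $\sum_kr_k^{n-2}\lesssim1$. By H\"older's inequality,
\[
\sum_kw(y_k,5r_k)\lesssim\Bigl(\sum_k\abs{B(y_k,r_k)}\Bigr)^{1-p}\Bigl(\sum_kr_k^{n-2}\Bigr)^p\lesssim w(x_i,1).
\]
Since $\mu_i(S_i')\ge\frac12$, one of the balls $B(y_k,5r_k)$, which we denote by $B(y_i^*,t_i)$, satisfies
\[
\mu_i(B(y_i^*,t_i))\gtrsim w(y_i^*,t_i)/w(x_i,1).
\]
It follows that the manifolds $(M_i,t_i^{-2}g_i)$, with base points $y_i^*$ and sets $S_i\cap B(y_i^*,t_i)$, again form a concentrating sequence.

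In the new metric there is a point at distance $\frac15$ from $y_i^*$ where the map \eqref{rescaled}, with $y_i=y_i^*$, has norm at most $\frac1{10}$. Hence the limit map is not an isometry, and the new factor $Y$ is not a point.
\end{proof}

We fix a concentrating sequence, chosen as in Lemma~\ref{lem-fiber} if $j=n-2$. The measures $\mu_i$ converge weakly to a probability measure $\mu$ supported in the closed unit ball of $X$. By \eqref{frost},
\begin{equation}\label{frost-limit}
\mu(B(z,t))\le C_1w(z,t),\quad\forall z\in X,\quad\forall t\in(0,1].
\end{equation}

\begin{lemma}\label{lem-gain}
There is a compact set $K\subset Y$ with $\mu(\bR^j\times K)>0$ that has the following property. For each $\delta>0$ there is $r_0\in(0,1]$ such that $(X,d/r,z)$ is $(j+1,\delta)$-close for all $z\in\bR^j\times K$ and $0<r\le r_0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the image of $\mu$ under the projection to $Y$. For $y\in Y$ and $t\le1$, the part of $\bR^j\times B(y,t)$ in the support of $\mu$ is covered by $\lesssim t^{-j}$ balls of radius $t$, each of measure $\lesssim t^j\fm_Y(B(y,t))$. By \eqref{frost-limit},
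\[
\nu(B(y,t))\lesssim C_1t^{-j}\bigl(t^j\fm_Y(B(y,t))\bigr)^{1-p}t^{(n-2)p}=C_1\fm_Y(B(y,t))^{1-p}\,t^{(N-2)p}.
\]
If $N\ge3$, this shows that $Y$ is not a point. If $N=2$, the same holds by our choice of the sequence. By Theorem~\ref{thm-straight}, $\nu$-almost every point of $Y$ is straight. Egorov's theorem gives a compact set $K$ with $\nu(K)>0$ on which $r^{-1}\diam B(y,r)\to2$ uniformly as $r\to0$.

Let $y_l\in K$ and $r_l\to0$. In any limit of $(Y,d_Y/r_l,y_l)$, the closed ball of radius $R$ about the base point has diameter $2R$ for every $R$. Such a limit contains a line, and it splits off $\bR$ by (F1). The lemma follows by compactness.
\end{proof}

We can now reach a contradiction. Let $\varepsilon=\varepsilon(n,p)\in(0,1)$ be a number to be fixed below, and let $\delta$ be given by $(\mathrm B_{j+1})$. Take $r_0$ from Lemma~\ref{lem-gain}, with $\delta/2$ in place of $\delta$. Let $\mu'$ be the restriction of $\mu$ to $\bR^j\times K$, and set
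\[
\Theta=\sup\left\{\frac{\mu'(B(z,r))}{w(z,r)}:z\in\bR^j\times K,\ 0<r\le r_0\right\}\in(0,C_1].
\]
The covering argument in the proof of Lemma~\ref{lem-exist} gives
\begin{equation}\label{upper}
\mu'(\overline B(y,t))\lesssim\Theta\,w(y,t),\quad\forall y\in X,\quad\forall t\in(0,r_0].
\end{equation}
Fix $z\in\bR^j\times K$ and $r\le r_0$ such that
\begin{equation}\label{lower}
\mu'(B(z,r))\ge\tfrac12\Theta\,w(z,r),
\end{equation}
and choose $z_i\in M_i$ converging to $z$. For large $i$, we may apply $(\mathrm B_{j+1})$ to $(M_i,r^{-2}g_i,z_i)$. Scaling back, we get an $\varepsilon$-thin family $\set{B_{i,k}}_k$ in $B(z_i,r)$ such that
\begin{equation}\label{good}
\mu_i\Bigl(B(z_i,r)\setminus\bigcup_kB_{i,k}\Bigr)\le\frac{Cw(z_i,r)}{\Lambda_i\,w(x_i,1)}\to0.
\end{equation}

Let $\rho\in(0,1)$. By \eqref{frost}, \eqref{gauge}, and thinness, the balls $B_{i,k}$ of radius less than $\rho r$ have total $\mu_i$-measure at most $C'\rho^{2(q-p)}$, where $C'$ is independent of $i$ and $\rho$. By thinness and volume doubling, the number of the other balls is bounded independently of $i$. Along a subsequence, they converge to finitely many balls $B(y_k,r_k)$ in $X$ with $r_k\le r$, and \eqref{gauge} gives
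\[
\sum_kw(y_k,r_k)\lesssim\varepsilon\,w(z,r).
\]
The set $B(z,r)\setminus\bigcup_k\overline B(y_k,r_k)$ is open. By \eqref{good} and the weak convergence of $\mu_i$, its $\mu$-measure is at most $C'\rho^{2(q-p)}$. Combining this with \eqref{upper} and \eqref{lower}, we arrive at
\[
\tfrac12\Theta\,w(z,r)\le C_2\,\varepsilon\,\Theta\,w(z,r)+C'\rho^{2(q-p)},
\]
where $C_2$ depends only on $n$ and $p$. If $\varepsilon$ was chosen with $C_2\varepsilon\le\frac14$, this is impossible for small $\rho$. Proposition~\ref{prop-step} is proved, and with it Theorem~\ref{thm-main}.
\qed

\section{Weak type-$(1,1)$ estimates}\label{sec3}

In this section and in the Appendix, we assume $\Ric\ge-(n-1)$ and write $B_r=B(o,r)$. All constants depend only on $n$.

\subsection{An estimate for differential forms}

For forms of degree two, the Weitzenb\"ock formula involves the full curvature tensor, which is the quantity we are trying to estimate. We avoid it by using a first order identity.

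\begin{lemma}\label{lem-forms}
Let $\alpha$ and $\zeta$ be smooth $k$-forms on $B_2$, where $k\ge1$ and $\alpha$ has compact support. Then for any $t>0$,
\[
\bigl|\set{\abs{\nabla\langle\alpha,\zeta\rangle}>t}\bigr|\lesssim\frac1t\int_{B_2}\Bigl((\abs{d\alpha}+\abs{d^*\alpha})\abs{\zeta}+\abs{\alpha}\abs{\nabla\zeta}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_n$ be a local orthonormal frame with dual coframe $e^1,\ldots,e^n$, and let $\iota_l$ denote contraction with $e_l$. Define a compactly supported two-form $\Xi$ by
\[
\Xi_{jl}=\langle\iota_l\alpha,\iota_j\zeta\rangle-\langle\iota_j\alpha,\iota_l\zeta\rangle.
\]
Recall that $d=\sum_je^j\wedge\nabla_j$, $d^*=-\sum_j\iota_j\nabla_j$, and $e^j\wedge\iota_l\omega=\delta_{jl}\omega-\iota_l(e^j\wedge\omega)$. We compute
\begin{align*}
(\dv\Xi)_l:=\sum_j\nabla_j\Xi_{jl}
&=\sum_j\langle e^j\wedge\iota_l\nabla_j\alpha,\zeta\rangle+\langle d^*\alpha,\iota_l\zeta\rangle+O(\abs{\alpha}\abs{\nabla\zeta})\\
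&=\nabla_l\langle\alpha,\zeta\rangle-\langle\iota_ld\alpha,\zeta\rangle+\langle d^*\alpha,\iota_l\zeta\rangle+O(\abs{\alpha}\abs{\nabla\zeta}).
\end{align*}
Set $f=\langle\alpha,\zeta\rangle$ and $Z=\nabla f-\dv\Xi$. Then $\abs{Z}$ is bounded by a multiple of the integrand in the statement. Since $d^*d^*\Xi=0$, we have $\Delta f=\dv Z$, and Lemma~\ref{lem-cz} in the Appendix applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-weak}}

Assume first that $M$ is oriented. Set
\[
\theta^a=du^a\quad(1\le a\le n-1),\qquad\theta^n=*(du^1\wedge\cdots\wedge du^{n-1}),\qquad\Gamma=1+\sum_a\abs{\nabla^2u^a},
\]
and let $X_i$ be the vector field dual to $\theta^i$. For $1\le i\le n$, we have
\begin{equation}\label{frame}
\abs{\theta^i}\lesssim1,\quad\abs{\nabla\theta^i}\lesssim\Gamma,\quad d^*\theta^i=0,\quad\abs{\nabla^*\nabla\theta^i}\lesssim\abs{\Ric}+\Gamma^2.
\end{equation}
The last bound follows from $\nabla^*\nabla du^a=-\Ric(du^a)$ and the product rule.

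The Gram matrix of $\theta^1,\ldots,\theta^{n-1}$ has bounded entries and determinant $J^2$, so its least eigenvalue is $\gtrsim J^2$. Also, $\theta^n$ is orthogonal to these forms and has length $J$. Therefore,
\begin{equation}\label{span}
J^2g\lesssim\sum_{i=1}^n\theta^i\otimes\theta^i.
\end{equation}
Note also that $J^2=\abs{\theta^n}^2$ is smooth and bounded, and that $\abs{\nabla(J^2)}\lesssim\Gamma$.

We claim that
\begin{equation}\label{L1}
\int_{B_2}\left(\Gamma^2+J^2\abs{\Ric}\right)\lesssim\abs{B_1}.
\end{equation}
Let $T=\Ric+(n-1)g\ge0$. Multiply the Bochner formula
\[
\tfrac12\Delta\abs{\nabla u^a}^2=\abs{\nabla^2u^a}^2+\Ric(X_a,X_a)
\]
by the square of a cutoff function supported in $B_4$, integrate by parts once, and use Young's inequality. This gives
\[
\int_{B_3}\Bigl(\Gamma^2+\sum_{a<n}T(X_a,X_a)\Bigr)\lesssim\abs{B_1}.
\]
For a compactly supported one-form $\omega$, the Weitzenb\"ock formula yields $\int\Ric(\omega,\omega)\le\int(\abs{d\omega}^2+\abs{d^*\omega}^2)$. Taking $\omega$ to be $\theta^n$ times a cutoff function supported in $B_3$, we get $\int_{B_2}T(X_n,X_n)\lesssim\abs{B_1}$. Since $T\ge0$, the inequality \eqref{span} implies $J^2\abs{T}\lesssim\sum_iT(X_i,X_i)$, and \eqref{L1} follows.

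Next, let $\gamma_{ijk}=\langle\nabla_{X_i}X_j,X_k\rangle$ and
\[
P_{ijk}:=\gamma_{ijk}+\gamma_{ikj}=\bigl\langle d\langle\theta^j,\theta^k\rangle,\theta^i\bigr\rangle,\qquad
Q_{ijk}:=\gamma_{ijk}-\gamma_{kji}=\langle d\theta^j,\theta^i\wedge\theta^k\rangle.
\]
As in the Koszul formula, we have
\begin{equation}\label{koszul}
2\gamma_{ijk}=P_{ijk}-P_{jki}+P_{kij}-Q_{ikj}+Q_{jik}-Q_{kji}.
\end{equation}
Each term on the right is of the form $\langle\omega,\zeta\rangle$, where $\omega$ is one of the forms $d\langle\theta^j,\theta^k\rangle$ or $d\theta^j$, and where $\abs{\zeta}\lesssim1$ and $\abs{\nabla\zeta}\lesssim\Gamma$. Since $d^*\theta^j=0$, we have $d^*d\theta^j=\nabla^*\nabla\theta^j+\Ric(\theta^j)$. Hence, in both cases, \eqref{frame} gives
\[
d\omega=0,\qquad\abs{\omega}\lesssim\Gamma,\qquad\abs{d^*\omega}\lesssim\abs{\Ric}+\Gamma^2.
\]
Take $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$ and $\abs{\eta}+\abs{\nabla\eta}\lesssim1$. The form $\alpha=\eta J^2\omega$ satisfies
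\[
(\abs{d\alpha}+\abs{d^*\alpha})\abs{\zeta}+\abs{\alpha}\abs{\nabla\zeta}\lesssim\Gamma^2+J^2\abs{\Ric}.
\]
By Lemma~\ref{lem-forms}, \eqref{L1}, and \eqref{koszul}, we obtain
\begin{equation}\label{weak-gamma}
\bigl|\set{x\in B_1:\abs{\nabla(J^2\gamma_{ijk})}>t}\bigr|\lesssim\abs{B_1}/t,\quad\forall t>0.
\end{equation}

By the definition of the curvature tensor and \eqref{frame},
\[
\langle\Rm(X_i,X_j)X_k,X_l\rangle=X_i\gamma_{jkl}-X_j\gamma_{ikl}+O(\Gamma^2).
\]
We use \eqref{span} in each of the four arguments of $\Rm$ and then multiply by $J^2$, to get
\[
J^6\abs{\Rm}\lesssim J^2\sum_{i,j,k,l}\abs{\langle\Rm(X_i,X_j)X_k,X_l\rangle}\lesssim\sum_{i,j,k}\abs{\nabla(J^2\gamma_{ijk})}+\Gamma^2.
\]
The desired estimate follows from \eqref{weak-gamma}, \eqref{L1}, and Chebyshev's inequality.

If $M$ is not orientable, we lift the functions $u^a$ to the orientation double cover. The unit ball about a lift of $o$ projects onto $B_1$ and has volume at most $2\abs{B_1}$, so the estimate on the cover implies the one on $M$.
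\qed

\section{Appendix}

We prove here the lemma used in Section~\ref{sec3}. No kernel estimates are needed. The bad pieces of the decomposition are made orthogonal to the gradients of local harmonic functions, and as a result their potentials are compactly supported.

\begin{lemma}\label{lem-cz}
Let $f$ be a smooth function and $Z$ a smooth vector field, both compactly supported in $B_2$, such that $\Delta f=\dv Z$. Then for any $t>0$,
\[
\bigl|\set{\abs{\nabla f}>t}\bigr|\lesssim\frac1t\int\abs{Z}.
\]
\end{lemma}

\begin{proof}
Let $O$ be the union of all balls $B$ of radius at most one with $\fint_B\abs{Z}>t$. Then $O\subset B_4$ and $\abs{Z}\le t$ outside $O$. By Vitali's lemma,
\begin{equation}\label{maximal}
\abs{O}\lesssim\frac1t\int\abs{Z}.
\end{equation}
If $O$ contains a ball of radius $\frac1{10}$, then $\abs{B_2}\lesssim\abs{O}$ and we are done. We may thus assume that $O\ne M$ and $\rho(x):=d(x,M\setminus O)\le\frac1{10}$ for all $x$.

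By Vitali's lemma again, there are points $x_l\in O$ such that the balls $B(x_l,\rho(x_l)/20)$ are disjoint and the balls $D_l=B(x_l,\rho(x_l)/4)$ cover $O$. Let $D_l^*=B(x_l,\rho(x_l)/2)\subset O$. Since $\rho$ is comparable to $\rho(x_l)$ on $D_l^*$, volume doubling shows that the balls $D_l^*$ have bounded overlap. Since $B(x_l,2\rho(x_l))$ is not contained in $O$, we have $\int_{D_l}\abs{Z}\lesssim t\abs{D_l}$. We partition $O$ into Borel sets $E_l\subset D_l$.

Let $h\in W^{1,2}(D_l^*)$ be harmonic. The Bochner formula gives $\Delta\abs{\nabla h}^2\ge-2(n-1)\abs{\nabla h}^2$. By the mean value inequality for subsolutions,
\[
\Bigl|\int_{E_l}\langle Z,\nabla h\rangle\Bigr|\lesssim t\abs{D_l}\sup_{D_l}\abs{\nabla h}\lesssim t\abs{D_l}^{\frac12}\norm{\nabla h}_{L^2(D_l^*)}.
\]
By the Riesz representation theorem, there is a vector field $Z_l$, vanishing outside $D_l^*$, such that $\int\abs{Z_l}^2\lesssim t^2\abs{D_l}$ and $b_l:=\chi_{E_l}Z-Z_l$ satisfies
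\begin{equation}\label{cancel}
\int_{D_l^*}\langle b_l,\nabla h\rangle=0\quad\text{for all harmonic }h\in W^{1,2}(D_l^*).
\end{equation}

The complement of $D_l^*$ has nonempty interior, so the Dirichlet problem in $D_l^*$ is uniquely solvable. Let $v_l\in W^{1,2}_0(D_l^*)$ solve $\Delta v_l=\dv b_l$ in $D_l^*$, and extend it by zero. Then $\norm{\nabla v_l}_{L^2}\le\norm{b_l}_{L^2}$. We claim that the equation holds on all of $M$. Given $\varphi\in W^{1,2}_{\rm loc}(M)$, write $\varphi=h+\varphi_0$ in $D_l^*$, where $h$ is harmonic and $\varphi_0\in W^{1,2}_0(D_l^*)$. By \eqref{cancel} and the harmonicity of $h$,
\[
\int\langle b_l,\nabla\varphi\rangle=\int\langle b_l,\nabla\varphi_0\rangle=\int\langle\nabla v_l,\nabla\varphi_0\rangle=\int\langle\nabla v_l,\nabla\varphi\rangle,
\]
which proves the claim.

For each $L$, the compactly supported function $f_L=f-\sum_{l\le L}v_l$ therefore solves $\Delta f_L=\dv(Z-\sum_{l\le L}b_l)$ on $M$. Moreover, $\nabla f_L=\nabla f$ outside $O$. Testing the equation with $f_L$, we get
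\[
\int_{M\setminus O}\abs{\nabla f}^2\le\int\Bigl|Z-\sum_{l\le L}b_l\Bigr|^2.
\]
We let $L\to\infty$ and use the bounded overlap and \eqref{maximal} to obtain
\[
\int_{M\setminus O}\abs{\nabla f}^2\lesssim\int_{M\setminus O}\abs{Z}^2+\sum_l\int\abs{Z_l}^2\lesssim t\int\abs{Z}+t^2\abs{O}\lesssim t\int\abs{Z}.
\]
Chebyshev's inequality on $M\setminus O$ and \eqref{maximal} finish the proof.
\end{proof}

\end{document}
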